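\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[vmargin=1in,hmargin=1.25in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{stepx}{Step}
\newenvironment{step}[1]{\renewcommand\thestepx{#1}\stepx}{\endstepx}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Conf}{Conf}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cP{\mathcal{P}}
\newcommand\cI{\mathcal{I}}
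\newcommand\oS{\overline{S}}
\newcommand\pair[1]{\langle #1\rangle}

\title[The optimal stable range for levels prime to $6$]{The optimal stable range for the moduli space of curves with level structures prime to $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $g\geq 4$ and $\ell$ prime to $6$, we prove that adding a level-$\ell$ structure does not change the rational cohomology of the moduli space of genus $g$ curves in degrees less than $g$. For $\ell=7$, it does change it in degree $g$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Sigma_{g,p}^b$ for an oriented surface of genus $g$ with $p$ punctures and $b$ boundary components, and $\Mod_{g,p}^b$ for its pure mapping class group. Indices equal to $0$ are dropped. The moduli space $\mathcal M_{g,p}$ of curves has the rational cohomology of $\Mod_{g,p}$, and its finite covers correspond to finite-index subgroups. Putman \cite{PutmanStable} proved that the covers given by level structures have no new rational cohomology in low degrees. This paper is about where that range of degrees ends.

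\subsection{Main theorem}
The level-$\ell$ subgroup $\Mod_{g,p}^b(\ell)$ consists of the mapping classes that act trivially on $\HH_1(\Sigma_{g,p}^b;\Z/\ell)$.

\begin{maintheorem}\label{thm:A}
Let $g\geq 4$ and $p,b\geq 0$, and let $\ell$ be prime to $6$. Then the map
$\HH_k(\Mod_{g,p}^b(\ell);\Q)\to \HH_k(\Mod_{g,p}^b;\Q)$
is an isomorphism if $g\geq k+1$.
\end{maintheorem}

\subsection{Prior work}
For all $\ell$, this map was shown to be an isomorphism by Hain \cite{Hain} for $k=1$ and $g\geq3$, by Putman \cite{PutmanH2} for $k=2$ and $g\geq5$, and by Putman \cite{PutmanStable} for $g\geq 2k^2+7k+2$. Putman also explained how such a theorem would follow from the algebraicity of the homology of the Torelli group $\cI_g$. Gaifullin \cite{Gaifullin} has since proved that $\HH_k(\cI_g;\Q)$ is a finite-dimensional algebraic representation of $\Sp_{2g}(\Z)$ for $k\leq g-2$. This gives the range $g\geq k+2$, the best one we know of in the literature.

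Gaifullin uses Minahan's theorem \cite{Minahan} that the complex of homologous curves is $(g-3)$-acyclic. That complex has dimension $g-2$, and his argument does not reach degree $g-1$. The closest result in degree $g-1$ concerns $g=3$: Gaifullin \cite{GaifullinThree} proved that $\HH_2(\cI_3;\Z)$ is finitely generated and that the eigenvalues of a transvection on it are $120$th roots of unity.

\subsection{Necessity of hypotheses}
The bound $g\geq k+1$ in Theorem \ref{thm:A} cannot be lowered. To see this, it is enough to pull back one of the classical holomorphic $g$-forms on a Siegel modular variety (cf.\ Weissauer \cite{Weissauer}).

\begin{proposition}\label{prop:sharp}
Let $g\geq 1$ and $p,b\geq0$. Assume that $\ell$ has a prime factor $s\geq7$ with $s\equiv 3\pmod 4$. Then $\HH_g(\Mod_{g,p}^b(\ell);\Q)\to \HH_g(\Mod_{g,p}^b;\Q)$ is not injective.
\end{proposition}

We do not know whether Theorem \ref{thm:A} holds for $k=g-1$ when $\ell$ is divisible by $2$ or $3$. Our next theorem reduces that question to the single level $96$.

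\subsection{General levels and the standard representation}
Theorem \ref{thm:A} is the case $r=0$ and $\ell_0=1$ of the following, whose range does not depend on $r$.

\begin{maintheorem}\label{thm:B}
Let $g\geq4$ and $p,b,r\geq0$ and $\ell\geq1$. Set $\ell_0=\gcd(\ell,96)$. Then the map
\[\HH_k\bigl(\Mod_{g,p}^b(\ell);\HH_1(\Sigma_{g,p}^b;\Q)^{\otimes r}\bigr)\to \HH_k\bigl(\Mod_{g,p}^b(\ell_0);\HH_1(\Sigma_{g,p}^b;\Q)^{\otimes r}\bigr)\]
is an isomorphism if $g\geq k+1$.
\end{maintheorem}

In particular, the $(g-1)$st Betti number of $\Mod_{g,p}^b(\ell)$ is bounded independently of $\ell$.

\subsection{Sketch of proof}
The main point is that $\HH_{g-1}(\Mod_g;V)=0$ for an irreducible representation $V$ of $\Sp_{2g}(\Z/\ell)$ that does not come from level $\ell_0$. As in \cite{PutmanStable}, we use a coefficient system on a complex of curves to pass to surfaces with more punctures. Our system assigns to a multicurve the part of $V$ on which certain unipotent elements have nontrivial eigenvalues. Trivial representations of stabilizers therefore never occur, and we need to know nothing about the unstable homology of mapping class groups.

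We then cut at most twice more, choosing the eigenvalues so that many separating twists on the resulting surface act by nontrivial scalars. The stabilizers of these separating curves are acyclic, which is the mechanism behind \cite{Gaifullin}. The extra degree comes from the vanishing of the low-degree twisted homology of configuration spaces. The number $96$ ensures that there are enough eigenvalues to choose from.

\subsection{Outline of paper}
We prove our connectivity results in \S\ref{sec:curves} and \S\ref{sec:systems}, and use them in \S\ref{sec:level} and \S\ref{sec:cut} to prove vanishing theorems for punctured surfaces. Theorem \ref{thm:B} is proved in \S\ref{sec:proof} and Proposition \ref{prop:sharp} in \S\ref{sec:theta}.

\section{Complexes of curves}\label{sec:curves}

\subsection{Conventions}
Vector spaces are over $\C$. The letter $S$ denotes a connected oriented surface of genus $h$ with negative Euler characteristic, finitely many punctures, and no boundary. Its pure mapping class group is $\Mod(S)$, and $\oS$ is the result of filling in its punctures. The intersection pairing is $\omega$. A loop around the puncture $i$ has class $\partial_i\in\HH_1(S)=\HH_1(S;\Z)$, and $\partial_I=\sum_{i\in I}\partial_i$.

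A \emph{multicurve} $\sigma$ is a possibly empty simplex of the curve complex. We regard the components of $S_\sigma=S\setminus\sigma$ as punctured surfaces, and call $\sigma$ \emph{nonseparating} if there is only one. The \emph{complexity} of a surface of genus $h$ with $n$ punctures is $3h-3+n$. If $\sigma\neq\emptyset$, each component of $S_\sigma$ has smaller complexity than $S$.

For a chain complex $C$, let $\low(C)$ be the least degree in which it has nonzero homology, and let $C[j]$ be $C$ with its degrees raised by $j$. We identify a simplicial complex with its augmented chain complex. Thus $\low(\emptyset)=-1$ and $\low(X*Y)=\low(X)+\low(Y)+1$.

\subsection{Filling in punctures}
Let $S_0$ be obtained from $S$ by filling in some punctures, and assume that $S_0$ is a closed torus or has negative Euler characteristic. A \emph{lift} of a multicurve $\sigma$ on $S_0$ is a multicurve on $S$ whose curves stay essential in $S_0$ and have $\sigma$ as their set of images. If a single puncture is filled in, the lifts of $\sigma$ are the vertices and edges of a tree, by Kent--Leininger--Schleimer \cite[Theorem 7.1]{KLS}. When $S_0$ is a closed torus or $\sigma=\emptyset$, this tree is a point.

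\begin{lemma}\label{lem:fill}
For any set $\mathcal U$ of multicurves on $S_0$, ordered by inclusion, the poset of all their lifts maps to $\mathcal U$ by a homotopy equivalence.
\end{lemma}
\begin{proof}
We can assume that one puncture is filled in. Discarding curves retracts the preimage of $\mathcal U_{\geq\sigma}$ onto the poset of lifts of $\sigma$, which is contractible. Now apply Quillen's fiber lemma.
\end{proof}

\subsection{Multicurves carrying a homology class}
For $x\in\HH_1(\oS)$, let $\cP(S,x)$ be the poset of multicurves whose span in $\HH_1(\oS)$ contains $x$. By duality, $M\in\cP(S,x)$ exactly when $\omega(x,-)$ vanishes on $\HH_1(S_M)$.

\begin{lemma}\label{lem:cycles}
The poset $\cP(S,x)$ is contractible.
\end{lemma}
\begin{proof}
If $x=0$, the empty multicurve is a minimum, so assume that $x\neq0$. After discarding the curves that are inessential in $\oS$, Lemma \ref{lem:fill} reduces us to the case $S=\oS$.

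Bestvina--Bux--Margalit \cite{BBM} proved that their complex of minimizing cycles $\mathcal B_x$ is contractible. Its cells are the compact polytopes of nonnegative weightings of an oriented multicurve that represent $x$. Taking supports maps its poset of cells to $\cP(S,x)$. For $M\in\cP(S,x)$, orient the curves of $M$ arbitrarily and consider the affine space $\{t\in\R^M\mid\sum t_c[c]=x\}$. The coordinate hyperplanes induce an essential arrangement in it, whose bounded cells are the cells of $\mathcal B_x$ supported in $M$. The bounded cells of an essential arrangement form a contractible complex \cite[Theorem 4.5.7]{OM}, so Quillen's fiber lemma applies.
\end{proof}

\subsection{Splitting curves}
Partition the punctures of $S$ into nonempty sets $I$ and $I'$. Let $X(S,I)$ be the subcomplex of the curve complex spanned by the curves that separate $I$ from $I'$. The acyclicity of such complexes of splitting curves is an ingredient of Minahan's work \cite{Minahan}. We give a direct proof of the bound we need using arcs, which also appear in the recent treatment \cite{OnMinahan} of his theorem.

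\begin{proposition}\label{prop:split}
If $|I|,|I'|\geq2$, then $\low X(S,I)\geq h$.
\end{proposition}
\begin{proof}
Allow $I$ and $I'$ to be singletons. Set $\epsilon=1$ if $|I|\geq2$ and $\epsilon=0$ otherwise, and define $\epsilon'$ from $I'$ in the same way. We prove by induction on $|\chi(S)|$ that $X=X(S,I)$ satisfies
\[\low(X)\geq d:=h-2+\epsilon+\epsilon'.\]
Replace the punctures by boundary components. Choose two points on the components in $I'$, on different components if $\epsilon'=1$. Let $A(S)$ be the complex of nonseparating systems of arcs joining these points. By Harer \cite[Theorem 1.4]{Harer} (see also \cite{Wahl}), we have $\low A(S)\geq 2h-1+\epsilon'$. Let $Y$ be the complex whose simplices are disjoint unions $\alpha\cup\sigma$ with $\alpha\in A(S)$ and $\sigma\in X$. It is enough to prove that $\low(Y/X)\geq d+1$ and $\low(Y)\geq d$.

Filter $Y/X$ by the number $a\geq1$ of arcs. The graded piece for $\alpha$ is $X_\alpha[a]$, where $X_\alpha\subset X$ is spanned by the curves disjoint from $\alpha$. The cut surface $S_\alpha$ has genus $h_\alpha\geq h-a+\epsilon'$. If it has at least two boundary components outside $I$, then $X_\alpha=X(S_\alpha,I)$, so $\low(X_\alpha)\geq h_\alpha-1+\epsilon$. If it has only one, then either that component gives a cone point of $X_\alpha$, or $S_\alpha$ is an annulus and $h_\alpha=\epsilon=0$. The same bound holds in these cases. Hence $\low(X_\alpha[a])\geq d+1$.

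Next, $\low A(S)\geq d$. For a simplex of $Y$ not in $A(S)$, consider its curve nearest to $I'$. It cuts $S$ into surfaces $S_1\supset I$ and $S_2\supset I'$ of genera $h_1$ and $h_2$. Filter $Y/A(S)$ by $h_1$. The graded pieces are sums of the complexes $(X(S_1,I)*A(S_2))[1]$, for which $\low$ is at least $(h_1-2+\epsilon)+(2h_2-1+\epsilon')+2\geq d$.
\end{proof}

\section{Coefficient systems defined by eigenvalues}\label{sec:systems}

\subsection{Markings}
A \emph{marking} of $S$ consists of a class $x\in\HH_1(\oS)$, a finite-dimensional vector space $W$, and operators $E_c\in\GL(W)$ indexed by
$x^\perp=\{c\in\HH_1(S)\mid\omega(x,c)=0\}$.
We require that the $E_c$ generate a finite group and that $E_{c+c'}=E_cE_{c'}$ whenever $\omega(c,c')=0$. The marking is \emph{ramified} if for some puncture $i$ the operator $E_{\partial_i}$ does not have the eigenvalue $1$.

Let $\Omega\subset\C^\times$ be closed under inversion. If $\sigma$ is a multicurve in $x^\perp$, the operators $E_c$ with $c\in\sigma$ commute. Let $W_\Omega(\sigma)$ be the sum of their joint eigenspaces for which all eigenvalues lie in $\Omega$. This space grows when we pass to a face, so we get an augmented simplicial chain complex
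\[C_\Omega(S)=\bigoplus_{\sigma\subset x^\perp}W_\Omega(\sigma),\qquad\text{with $W_\Omega(\sigma)$ in degree $|\sigma|-1$}.\]
The nonseparating $\sigma$ span a subcomplex $N_\Omega(S)$.

Each component $Q$ of $S_\sigma$ inherits a marking on each joint eigenspace of $\sigma$. Its class $x_Q$ is determined by $\omega(x_Q,-)=\omega(x,-)$ on $\HH_1(Q)$. The operators for different components commute, so the eigenspace is a direct sum of tensor products of markings of the components. We can therefore estimate $\low$ for multicurves containing $\sigma$ exactly as for a join.

\subsection{Vanishing theorem}
Let $\zeta$ be a root of unity of order at least $5$. We use the sets
\[\Omega_0=\C^\times,\qquad\Omega_1=\C^\times\setminus\{1\},\qquad\Omega_2=\C^\times\setminus\{1,\zeta,\zeta^{-1}\}.\]
For $i=1,2$ they have the following property:
\begin{equation}\label{eq:shift}
\text{if $a\neq1$ and $t\in\Omega_{i-1}\setminus\Omega_i$, then $at\in\Omega_i$ or $at^{-1}\in\Omega_i$.}
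\end{equation}
For $i=2$, this holds because $\{1,\zeta,\zeta^2\}\cap\{1,\zeta^{-1},\zeta^{-2}\}=\{1\}$.

\begin{theorem}\label{thm:conn}
Fix a marking of $S$, and let $\Omega$ be one of $\Omega_0,\Omega_1,\Omega_2$.
\begin{itemize}
\item[(i)] We have $\low(C_\Omega(S)/N_\Omega(S))\geq h$.
\item[(ii)] Assume that the punctures have a partition $I\sqcup I'$ with $|I|,|I'|\geq2$ such that the eigenvalues of $E_{\partial_I}$ lie in $\Omega$. Then $\low C_\Omega(S)\geq h$.
\item[(iii)] If $\Omega=\Omega_0$ or the marking is ramified, then $\low C_\Omega(S)$ and $\low N_\Omega(S)$ are at least $h-1$.
\item[(iv)] If $S$ is closed, $x\neq0$, and $E_x$ does not have the eigenvalue $1$, then $\low N_{\Omega_1}(S)\geq h-1$.
\end{itemize}
\end{theorem}
\begin{proof}
We use induction on the complexity of $S$.

\begin{step}{1}Part (i) holds.\end{step}
This is the standard argument for the nonseparating curve complex; see \cite[Proposition 4.8]{HV}. For a multicurve $\sigma$, let $\beta\subset\sigma$ consist of the curves whose two sides lie in different components of $S_\sigma$. Filter $C_\Omega(S)/N_\Omega(S)$ by $|\beta|$. If $S_\beta$ has components $Q_1,\ldots,Q_v$ of genera $h_1,\ldots,h_v$, then $v\geq2$ and $h=\sum h_j+|\beta|-v+1$. The graded piece for $\beta$ is a sum of joins of complexes $N_\Omega(Q_j)$, shifted by $|\beta|$. If $\Omega\neq\Omega_0$, the markings of the $Q_j$ are ramified at the punctures coming from $\beta$. By (iii) for the $Q_j$, this piece has $\low$ at least $|\beta|+\sum h_j-1=h+v-2\geq h$.

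\begin{step}{2}Part (ii) holds.\end{step}
Let $Y\subset C_\Omega(S)$ be spanned by the multicurves $\rho\cup\tau$ such that $\tau\in X(S,I)$ and $\rho$ is a nonseparating multicurve in the component of $S_\tau$ containing $I$. Here $W_\Omega(\rho\cup\tau)=W_\Omega(\rho)$. Filtering by $|\rho|$ gives the graded pieces $W_\Omega(\rho)\otimes X(S_\rho,I')[|\rho|]$. Thus $\low(Y)\geq h$ by Proposition \ref{prop:split}. The inclusion $N_\Omega(S)\to C_\Omega(S)$ factors through $Y$, and by (i) it is onto on homology in degrees less than $h$. This proves (ii).

\begin{step}{3}Part (iv) holds, as does part (iii) for $\Omega_0$.\end{step}
By (i), it is enough to treat either $N_\Omega(S)$ or $C_\Omega(S)$. If $x=0$, we use Harer's theorem that the nonseparating curve complex is $(h-2)$-connected \cite{Harer,HV}. If $x\neq0$, we show that $C_\Omega(S)$ is acyclic.

Every $M\in\cP(S,x)$ is nonempty and lies in $x^\perp$. Let $C(M)\subset C_\Omega(S)$ be spanned by its faces. This complex splits over the joint eigenspaces of $M$. Each summand is the eigenspace tensored with the full simplex on those curves of $M$ whose eigenvalue lies in $\Omega$. This simplex is nonempty: in case (iv), that is because $x$ is an integer combination of the curves of $M$. So $C(M)$ is acyclic.

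For a multicurve $\sigma\subset x^\perp$, the poset of $M\in\cP(S,x)$ containing $\sigma$ is the product of the posets $\cP(Q,x_Q)$ over the components $Q$ of $S_\sigma$. It is contractible by Lemma \ref{lem:cycles}. It follows that the map to $C_\Omega(S)$ from the homotopy colimit of the $C(M)$ over $\cP(S,x)$ is a quasi-isomorphism. Hence $C_\Omega(S)$ is acyclic.

\begin{step}{4}For $i=1,2$, part (iii) for $\Omega_{i-1}$ implies part (iii) for $\Omega_i$.\end{step}
Decomposing $W$, we can assume that the operators of the punctures are scalars. Their product is $1$ and the scalar $a$ of some puncture $w$ is not $1$, so there are at least two punctures. For a joint eigenspace in $W_{\Omega_{i-1}}(\sigma)$, let $\tau\subset\sigma$ consist of the curves whose eigenvalue is not in $\Omega_i$. The eigenspaces for which $\tau$ is nonseparating span a subcomplex $Y\subset C_{\Omega_{i-1}}(S)$. It contains both $C_{\Omega_i}(S)$ and $N_{\Omega_{i-1}}(S)$.

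Filter $Y/C_{\Omega_i}(S)$ by $|\tau|\geq1$. The graded pieces are sums of complexes $C_{\Omega_i}(S_\tau)[|\tau|]$. By \eqref{eq:shift}, part (ii) applies to $S_\tau$, with $I$ consisting of $w$ and a suitable side of a curve of $\tau$. Thus $\low(Y/C_{\Omega_i}(S))\geq h$. Together with (i), this shows that $N_{\Omega_i}(S)\to Y$ is injective on homology in degrees at most $h-2$. This map factors through $N_{\Omega_{i-1}}(S)$, which has no homology in those degrees. So $\low N_{\Omega_i}(S)\geq h-1$, and by (i) the same holds for $C_{\Omega_i}(S)$.
\end{proof}

\subsection{Unramified characters}
Let $\phi\colon\HH_1(S)\to\C^\times$ be a character of finite order. It defines a marking with $x=0$ and $W=\C$. For $\Omega_1$, the resulting complexes are the simplicial complexes $N_\phi(S)\subset C_\phi(S)$ of curves $c$ with $\phi(c)\neq1$.

\begin{proposition}\label{prop:unram}
If $S$ is closed and $\phi\neq1$, then $\low C_\phi(S)\geq h-2$.
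\end{proposition}
\begin{proof}
Let $N(S)$ be the complex of all nonseparating multicurves. Let $N'\subset N(S)$ consist of those $\sigma$ such that $\phi$ is nontrivial on $\HH_1(S_\sigma)$. It contains $N_\phi(S)$. If $\phi$ has order $m$, then $\sigma\notin N'$ exactly when the class in $\HH_1(S;\Z/m)$ dual to $\phi$ lies in the span of $\sigma$. The curves of $\sigma$ are part of a basis, so such a $\sigma$ has a unique minimal face $\rho\notin N'$. Filtering $N(S)/N'$ by $|\rho|$ gives the graded pieces $N(S_\rho)[|\rho|]$. Hence $\low(N(S)/N')\geq h-1$, so $\low(N')\geq h-2$.

Let $Y_j$ be the complex of multicurves whose curves in $\ker\phi$ form a simplex $\tau\in N'$ with $|\tau|\leq j$. Then $Y_0=C_\phi(S)$ and $N'\subset Y_h$, and $Y_j/Y_{j-1}$ is the sum of the $C_\phi(S_\tau)[j]$ over the $\tau\in N'$ with $|\tau|=j$. We claim that $Y_j\to Y_j/Y_{j-1}$ is onto on homology.

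Write $\tau=\{c_1,\ldots,c_j\}$. Choose disjoint one-holed tori, the $i$th containing $c_i$ and a curve $d_i$ that crosses $c_i$ once. Pushing one side of $c_i$ around a loop $\gamma$ in $S_\tau$ multiplies $\phi(d_i)$ by $\phi(\gamma)^{\pm1}$ and fixes the other $\phi(d_k)$. We can thus arrange that all $\phi(d_i)\neq1$. Let $S'$ be the complement of the tori. By Lemma \ref{lem:fill}, both $C_\phi(S')$ and $C_\phi(S_\tau)$ map to $C_\phi(\overline{S_\tau})$ by homotopy equivalences, so the inclusion of the first in the second is one too. The claim follows from the inclusion
\[\{c_1,d_1\}*\cdots*\{c_j,d_j\}*C_\phi(S')\subset Y_j,\]
in which each $\{c_i,d_i\}$ is a $0$-sphere.

Thus $C_\phi(S)\to Y_h$ is injective on homology. In degrees less than $h-2$, every homology class of $C_\phi(S)$ comes from $N_\phi(S)$ by Theorem \ref{thm:conn}(i). It dies in $N'$, so it is zero.
\end{proof}

\section{Level representations}\label{sec:level}

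\subsection{Definition}
From now on, the compact core $\widehat S$ of $S$ comes with an embedding in a closed surface $\Sigma$. The components of any $S_\sigma$ inherit such embeddings. A \emph{level representation} is a finite-dimensional representation $V$ of $\Mod(S)$ such that, for some $\ell$, all elements of $\Mod(\widehat S)$ that act trivially on $\HH_1(\Sigma;\Z/\ell)$ act trivially on $V$. For orthogonal classes $x,y\in\HH_1(\Sigma)$, set
\[t_x(v)=v+\omega(v,x)x\quad\text{and}\quad e_{x,y}(v)=v+\omega(v,x)y+\omega(v,y)x.\]

An irreducible level representation $V$ has the following structure.
\begin{itemize}
\item The action of a Dehn twist depends only on the class of its curve in $\HH_1(\Sigma)$. A twist about a curve of class $\partial_I$ therefore acts centrally, hence by a scalar $q(I)$. We have $q(I)=1$ if $I$ or its complement has at most one element. Set $\pair{i,j}=q(\{i,j\})$. Writing the full twist as the product of the standard pure braid generators gives $q(I)=\prod_{\{i,j\}\subset I}\pair{i,j}$.
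\item Pushing a puncture $z$ around a loop of class $c$ lifts to an element of $\Mod(\widehat S)$ that acts on $\HH_1(\Sigma)$ as $e_{c,\partial_z}^{\pm1}$ times a power of $t_{\partial_z}$. Boundary twists act trivially on $V$, so point-pushing gives a homomorphism $D_z\colon\HH_1(S)\to\GL(V)$ with $D_z(\partial_z)=1$. We fix the sign so that $D_z(\partial_i)=\pair{z,i}$. For $f\in\Mod(S)$ we have $fD_z(c)f^{-1}=D_z(f(c))$, so the characters occurring in $D_z$ form a single orbit. In particular, if $D_z^m\neq1$, then all of them have nontrivial $m$th power.
\item Two punctures $z,z'$ are \emph{twins} if $\partial_z+\partial_{z'}=0$ in $\HH_1(\Sigma)$. The two sides of a curve that has been cut are an example. For twins, $\pair{z,z'}=1$ and $D_{z'}=D_z^{-1}$.
\end{itemize}

\subsection{Excess}
The \emph{excess} $\ex(V)$ is the supremum of the integers $t$ such that
\[\HH_k(\Mod(S);V\otimes U)=0\quad\text{for all $k<h+t$}\]
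and all algebraic representations $U$ of $\Sp(\HH_1(\oS;\C))$. The letter $U$ will always denote such a representation.

We use two standard facts. First, the homology of a group vanishes if a central element acts on the coefficients by a scalar other than $1$. Second, if $C$ is a bounded complex of $G$-modules and $K\lhd G$, then
\begin{equation}\label{eq:HS}
\HH_j(K;\HH_\bullet(C))=0\text{ for }j<f\quad\Longrightarrow\quad\HH_k(G;C)=0\text{ for }k<\low(C)+f.
\end{equation}

Let $P$ be a component of $S_\beta$ of genus $h_P$ that is adjacent to all curves of $\beta$. Let $K_P\subset\Mod(S)$ be the image of $\Mod(\widehat P)$. It is a central extension of $\Mod(P)$ by the group generated by the twists about $\beta$.

\begin{lemma}\label{lem:restrict}
Let $V'$ be a finite-dimensional irreducible representation of $K_P$. If a twist about a curve of $\beta$ acts nontrivially on $V'$, then $\HH_\bullet(K_P;V'\otimes U)=0$. If $V'$ is a level representation of $\Mod(P)$, then $\HH_k(K_P;V'\otimes U)=0$ for $k<h_P+\ex(V')$.
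\end{lemma}
\begin{proof}
We can assume that $U$ is a tensor power of $\HH_1(\oS;\C)$. It then has a $K_P$-invariant filtration whose quotients are tensor powers of $\HH_1(\overline P;\C)$. Apply the first fact above, or the Hochschild--Serre spectral sequence, to each quotient.
\end{proof}

\subsection{Configuration spaces}
Suppose that filling in a set $J$ of punctures gives a surface $F$ of negative Euler characteristic. The kernel $B_J$ of $\Mod(S)\to\Mod(F)$ is the fundamental group of the aspherical space $\Conf_{|J|}(F)$ of ordered configurations. If $\pair{i,j}=1$ for all distinct $i,j\in J$, then $B_J$ acts on $V$ through $\HH_1(F)^{J}$. So $V$ is a sum of external products of characters, and the following lemma applies.

\begin{lemma}\label{lem:conf}
Let $F$ have genus $h$, and let $\chi_1,\ldots,\chi_m$ be nontrivial finite-order characters of $\HH_1(F)$. Let $n_i$ be the number of punctures of $F$ around which $\chi_i$ is nontrivial. Then $\HH_j(\Conf_m(F);\chi_1\boxtimes\cdots\boxtimes\chi_m)=0$ for $j<m/2$. This also holds for $j=m/2$, provided that $2h-2+n_i>0$ whenever $\chi_i\chi_k=1$ for some $k\neq i$.
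\end{lemma}
\begin{proof}
By duality we can work with cohomology. We use the Leray spectral sequence of $\Conf_m(F)\hookrightarrow F^m$, as described by Totaro \cite{Totaro}; our local system extends over $F^m$. The $E_2$ page is a sum over the partitions of $\{1,\ldots,m\}$ of tensor products over their blocks. A block $T$ contributes copies of $\HH^\bullet(F;\prod_{i\in T}\chi_i)$ with degrees raised by $|T|-1$. These lie in degrees greater than $|T|/2$, except for one class of degree $1$ when $T=\{i,k\}$ and $\chi_i\chi_k=1$. This proves the first assertion.

In degree $m/2$, a basis is indexed by the partitions into such pairs. The differential $d_2$ replaces one pair at a time by the class of the diagonal in $\HH^1(F;\chi_i)\otimes\HH^1(F;\chi_i^{-1})$. That class corresponds to the map $\HH^1_c(F;\chi_i)\to\HH^1(F;\chi_i)$, which has rank $2h-2+n_i>0$. Each resulting partition has exactly two singletons and so determines the partition it came from. Hence $d_2$ is injective in degree $m/2$.
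\end{proof}

\subsection{Separating twists}
The next lemma is our basic source of vanishing.

\begin{lemma}\label{lem:sep}
Let $V$ be an irreducible level representation. Let $I$ and $J$ be disjoint sets of punctures with $q(I\cup J')\neq1$ for all $J'\subset J$. If $\HH_j(B_J;V)=0$ for $j<f$, then $\ex(V)\geq1+f$.
\end{lemma}
\begin{proof}
Both $I$ and the complement of $I\cup J$ have at least two elements. Let $F$ be obtained by filling in $J$, and set $X=X(F,I)$. The group $\Mod(S)$ acts on $X$, and we claim that the stabilizer of each nonempty simplex has no homology with coefficients in $V\otimes U$.

More generally, let $S'$ be obtained by filling in a subset of $J$, and let $c$ be a curve on $S'$ that lifts a vertex of $X$. We show that $\HH_\bullet(G;V\otimes U)=0$ for every subgroup $G\subset\Mod(S)$ that fixes $c$ and contains the twists about all curves on $S$ lifting $c$. If $S'=S$, the twist about $c$ is central in $G$ and acts by some $q(I\cup J')\neq1$. Otherwise, restore one puncture and let $G$ act on the tree of lifts of $c$. The stabilizer of a vertex or an edge satisfies our hypothesis for that vertex or for an end of that edge. The claim follows by induction.

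Since $X$ is augmented, the claim gives
\[\HH_k(\Mod(S);V\otimes U)\cong\HH_{k-1}(\Mod(S);X\otimes V\otimes U).\]
The group $B_J$ acts trivially on $X$ and $U$. By Proposition \ref{prop:split} and \eqref{eq:HS}, the right side vanishes for $k-1<h+f$.
\end{proof}

\begin{corollary}\label{cor:sep}
Let $V$ be an irreducible level representation of $\Mod(S)$.
\begin{itemize}
\item[(a)] If some $\pair{i,j}\neq1$, then $\ex(V)\geq1$.
\item[(b)] If $z,z'$ are twins and $\pair{z,i}^4\neq1$ for at least three punctures $i$, then $\ex(V)\geq2$.
\item[(c)] Let $(z,z')$, $(w,w')$ and $(u_1,u_1'),\ldots,(u_e,u_e')$ be disjoint pairs of twins, with $e\geq1$ and $h+e\geq2$. Set $\xi=\pair{z,w}$ and $\eta_i=\pair{z,u_i}$. If $\xi^2\neq1$ and $\eta_i^2\notin\{1,\xi^2,\xi^{-2}\}$ for all $i$, then $\ex(V)\geq3$.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), take $I=\{i,j\}$ and $J=\emptyset$ in Lemma \ref{lem:sep}.

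For (b), some two of the three punctures, say $i$ and $j$, satisfy $(\pair{z,i}\pair{z,j})^2\neq1$, since otherwise the three fourth powers would be $1$. This number is the ratio of $q(\{z,i,j\})$ to $q(\{z',i,j\})$. Exchanging $z$ and $z'$ if necessary, we have $q(\{z,i,j\})\neq1$. Take $I=\{z,i\}$ and $J=\{j\}$. Since $D_j\neq1$, we can take $f=1$.

For (c), call $I\in\{\{z,w\},\{z,w'\}\}$ \emph{good for $i$} if $q(I\cup\{u_i\})\neq1$ and $q(I\cup\{u_i'\})\neq1$. If neither set is good for $i$, then $\eta_i\pair{w,u_i}$ and $\eta_i\pair{w,u_i}^{-1}$ both lie in $\{\xi^{\pm1}\}$, contrary to our assumption on $\eta_i^2$. Choose $I$ good for $1$ and set $J=\{u_1,u_1'\}$. Then $q(I\cup J)=q(I)\neq1$. The characters of $u_1$ and $u_1'$ are nontrivial around $z$ and $z'$. By Lemma \ref{lem:conf} we can take $f=2$, unless $h=0$ and $\pair{u_1,i}=1$ for all $i\neq z,z'$.

In that remaining case $e\geq2$ and both sets are good for $1$, so we choose $I$ good for $2$. Exchanging $u_2$ and $u_2'$ if necessary, we have $\eta_1\eta_2\neq1$. Since $\pair{u_1,u_2}=1$,
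\[q(I\cup\{u_1,u_2\})\,q(I\cup\{u_1',u_2'\})=q(I)^2\neq1.\]
So for $J=\{u_1,u_2\}$ or $J=\{u_1',u_2'\}$ we have $q(I\cup J)\neq1$. The characters of the two punctures in $J$ are nontrivial, and their product is nontrivial around $z$. Lemma \ref{lem:conf} again allows $f=2$.
\end{proof}

\section{Cutting around a puncture}\label{sec:cut}

Throughout this section, $V$ is an irreducible level representation of $\Mod(S)$ and $h\geq2$.

\subsection{A criterion}
Fix a puncture $z$, an integer $m$ with $D_z^m\neq1$, and $\Omega\in\{\Omega_1,\Omega_2\}$. Give $S$ the marking with $x=0$, $W=V$ and $E=D_z^m$. Then $C=C_\Omega(S)$ is a complex of $\Mod(S)$-modules with $V$ in degree $-1$.

A \emph{cut} consists of the following data:
\begin{itemize}
\item a nonempty multicurve $\beta$, all of whose curves are adjacent to the component $P$ of $S_\beta$ containing $z$;
\item an irreducible $K_P$-subrepresentation $V_P\subset W_\Omega(\beta)$ on which the twists about $\beta$ act trivially.
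\end{itemize}
Thus $V_P$ is a level representation of $\Mod(P)$. For each puncture $u$ of $P$ coming from $\beta$, we have $\pair{z,u}^m\in\Omega$. Corollary \ref{cor:sep}(a) gives $\ex(V_P)\geq1$.

Let $Q_1,\ldots,Q_v$ be the other components of $S_\beta$. Their operators $E_c$ commute with $K_P$, so each $Q_j$ has a marking on the $V_P$-isotypic part of $W_\Omega(\beta)$. Set $\gamma_j=1$ if this marking satisfies the hypothesis of Theorem \ref{thm:conn}(ii), and $\gamma_j=0$ otherwise. The \emph{weight} of the cut is
\[v+\gamma_1+\cdots+\gamma_v+\ex(V_P)\geq v+1.\]

\begin{lemma}\label{lem:cut}
Let $J$ be either $\{z\}$ or a pair of twins $\{z,z'\}$. Assume one of the following:
\begin{itemize}
\item[(i)] $\Omega=\Omega_1$ and $\pair{z,i}^m=1$ for all $i$. In this case set $t=|J|-1$.
\item[(ii)] $\Omega=\Omega_2$, the marking is ramified, and $\pair{z,i}^m\notin\Omega$ for all $i$. In this case set $t=|J|$.
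\end{itemize}
If every cut has weight at least $t+1$, then $\ex(V)\geq t$.
\end{lemma}
\begin{proof}
Write $G=\Mod(S)$, and let $C^+$ be the quotient of $C$ by its term in degree $-1$. We show that the outer terms of the exact sequence
\[\HH_k(G;C^+\otimes U)\longrightarrow\HH_k(G;V\otimes U)\longrightarrow\HH_{k-1}(G;C\otimes U)\]
vanish for $k<h+t$.

Let $F$ be obtained by filling in $J$. The marking descends to $F$, and no curve with an eigenvalue in $\Omega$ becomes inessential there. Decompose $V$ into characters of $E$. Lemma \ref{lem:fill} shows that the $G$-equivariant map $C\to C_\Omega(F)$ is a quasi-isomorphism. In case (i), the same is true of $C\to C_\Omega(\oS)$, so $\low(C)\geq h-2$ by Proposition \ref{prop:unram}. In case (ii), Theorem \ref{thm:conn}(iii) gives $\low(C)\geq h-1$. The group $B_J$ fixes all curves on $F$, so $\HH_\bullet(C)\otimes U$ is a sum of characters of $B_J$ that occur in $V$. By Lemma \ref{lem:conf}, these have no homology in degrees less than $|J|$. By \eqref{eq:HS}, the right term vanishes for $k-1<h+t-1$.

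For the left term, filter $C^+$ by the complexity of the component $P$ containing $z$. Deleting a curve adjacent to $P$ increases this complexity, and deleting any other curve does not change $P$. The graded pieces are therefore sums over multicurves $\beta$ as in the definition of a cut. The summand $C^\beta$ for $\beta$ is spanned by the unions of $\beta$ with multicurves in the $Q_j$. By Shapiro's lemma, we must bound the homology of the stabilizer of $\beta$ with coefficients in $C^\beta\otimes U$. It is enough to do so for its normal subgroup $K_P$.

This subgroup fixes all multicurves occurring in $C^\beta$. Decompose $C^\beta$ into $K_P$-isotypic parts. By Lemma \ref{lem:restrict}, only those belonging to cuts contribute. The markings of the $Q_j$ are ramified. If $Q_j$ has genus $h_j$, Theorem \ref{thm:conn} shows that the part belonging to $V_P$ has $\low$ at least $|\beta|-1+\sum(h_j+\gamma_j)$. By Lemma \ref{lem:restrict}, it contributes only in degrees at least
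\[|\beta|-1+\sum(h_j+\gamma_j)+h_P+\ex(V_P).\]
Since $h=h_P+\sum h_j+|\beta|-v$, this is $h-1$ plus the weight of the cut, and so is at least $h+t$.
\end{proof}

\subsection{Three applications}
The first application has no hypothesis on the order of $D_z$.

\begin{proposition}\label{prop:zero}
If $D_z\neq1$ for some puncture $z$, then $\ex(V)\geq0$.
\end{proposition}
\begin{proof}
By Corollary \ref{cor:sep}(a), we can assume that all $\pair{i,j}=1$. Apply Lemma \ref{lem:cut}(i) with $m=1$ and $J=\{z\}$. Every cut has weight at least $1$.
\end{proof}

\begin{proposition}\label{prop:two}
Let $(z,z')$ and $(w,w')$ be disjoint pairs of twins. Assume that $\xi=\pair{z,w}$ satisfies $\xi^{48}\neq1$, and that $\pair{z,i}=1$ for $i\neq w,w'$. Then $\ex(V)\geq2$.
\end{proposition}
\begin{proof}
The order of $\zeta=\xi^4$ does not divide $12$, so it is at least $5$. We apply Lemma \ref{lem:cut}(ii) with this $\zeta$, with $m=4$, and with $J=\{z,z'\}$. We must show that every cut has weight at least $3$. This is automatic if $v\geq2$.

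If $v=0$, the curves of $\beta$ give $e=|\beta|$ pairs of twins $(u_i,u_i')$ on $P$, with $h_P+e=h\geq2$ and $\pair{z,u_i}^4\notin\{1,\xi^{\pm4}\}$. So $\ex(V_P)\geq3$ by Corollary \ref{cor:sep}(c).

Let $v=1$, and let $u$ be a puncture of $Q_1$ coming from $\beta$. We need $\gamma_1=1$ or $\ex(V_P)\geq2$.

Suppose first that $z'$ lies in $Q_1$. On the $V_P$-isotypic part, the twist about a curve in $Q_1$ surrounding $u$ and $z'$ acts as $D_{z'}(\partial_u)=D_z(\partial_u)^{-1}\neq1$. The twists about the punctures of $Q_1$ act trivially, so this curve is neither null-homologous nor homologous to a loop around one puncture. Hence $Q_1$ has at least four punctures. Taking $I=\{u,z'\}$ shows that $\gamma_1=1$.

Suppose now that $z'$ lies in $P$. By Corollary \ref{cor:sep}(b), we can assume that at most two punctures $i$ of $P$ have $\pair{z,i}^4\neq1$. The product of these numbers is $1$, and those coming from $\beta$ lie in $\Omega_2$. So there are exactly two, and both lie in $\Omega_2$. Both punctures must then come from $\beta$, and neither $w$ nor $w'$ lies in $P$. Thus $\beta$ consists of two curves joining $P$ to $Q_1$, and $Q_1$ has at least four punctures, among them $w$ and $w'$. By \eqref{eq:shift}, either $I=\{u,w\}$ or $I=\{u,w'\}$ shows that $\gamma_1=1$.
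\end{proof}

\begin{proposition}\label{prop:one}
Assume that $h\geq3$ and that $z,z'$ are twins with $D_z^{48}\neq1$. Then $\ex(V)\geq1$.
\end{proposition}
\begin{proof}
By Corollary \ref{cor:sep}(a), we can assume that all $\pair{i,j}=1$. We apply Lemma \ref{lem:cut}(i) with $m=48$ and $J=\{z,z'\}$, and must show that every cut has weight at least $2$. This is automatic if $v\geq1$. If $v=0$ and $|\beta|\geq2$, then $\ex(V_P)\geq2$ by Corollary \ref{cor:sep}(b). If $v=0$ and $|\beta|=1$, then $P$ has genus $h-1\geq2$. Proposition \ref{prop:two}, with $w$ and $w'$ the two sides of $\beta$, gives $\ex(V_P)\geq2$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\subsection{The Torelli group}
We first record what follows from Gaifullin's theorem. The argument is the one proposed in the introduction of \cite{PutmanStable}.

\begin{lemma}\label{lem:torelli}
Let $g\geq3$, and let $V$ be a nontrivial irreducible representation of $\Sp_{2g}(\Z/\ell)$. Then $\HH_k(\Mod_g;V\otimes U)=0$ for $k\leq g-2$, and the map
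\[\HH_{g-1}(\cI_g;V\otimes U)\to\HH_{g-1}(\Mod_g;V\otimes U)\]
is onto.
\end{lemma}
\begin{proof}
For $j\leq g-2$, the representation $U'=\HH_j(\cI_g;\C)\otimes U$ is finite-dimensional and algebraic \cite{Gaifullin}. Congruence subgroups are Zariski dense, so $V\otimes U'$ and its dual have no $\Sp_{2g}(\Z)$-invariants. We use Borel's vanishing theorem in the range due to Tshishiku, as stated in \cite[Theorem 2.3]{KRW}. It says that for $g\geq 3$, a finite-dimensional representation of $\Sp_{2g}(\Z)$ that has no invariants and is algebraic on a finite-index subgroup has no cohomology in degrees less than $g$. So the Hochschild--Serre spectral sequence of $\cI_g\lhd\Mod_g$ has $E^2_{ij}=0$ for $i\leq g-1$ and $j\leq g-2$.
\end{proof}

\subsection{Closed surfaces}
Recall that $\ell_0=\gcd(\ell,96)$.

\begin{theorem}\label{thm:closed}
Let $g\geq4$, and let $V$ be an irreducible representation of $\Sp_{2g}(\Z/\ell)$ that does not factor through $\Sp_{2g}(\Z/\ell_0)$. Then $\HH_k(\Mod_g;V\otimes U)=0$ for $k\leq g-1$.
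\end{theorem}
\begin{proof}
For a primitive class $x\in\HH_1(\Sigma_g)$, Mennicke \cite{Mennicke} proved that $t_x^{\ell_0}$ normally generates the level-$\ell_0$ subgroup of $\Sp_{2g}(\Z)$. So $t_x^{96}$ acts nontrivially on $V$. Let $W\subset V$ be an eigenspace of $t_x$ whose eigenvalue $\lambda$ satisfies $\lambda^{96}\neq1$. Since $V$ is irreducible, it is spanned by such $W$ as $x$ and $\lambda$ vary. By Lemma \ref{lem:torelli}, it is enough to prove that the map
\begin{equation}\label{eq:zero}
\HH_{g-1}(\cI_g;W\otimes U)\longrightarrow\HH_{g-1}(\Mod_g;V\otimes U)
\end{equation}
is zero.

For $c\in x^\perp$, the element $e_{x,c}$ commutes with $t_x$. Let $E_c$ be the action of $e_{x,c}^{48}$ on $W$. This is a marking of $\Sigma_g$, and $E_x=\lambda^{96}\neq1$ because $e_{x,x}=t_x^2$. Let $N^+$ be the quotient of $N_{\Omega_1}(\Sigma_g)$ by its term in degree $-1$. By Theorem \ref{thm:conn}(iv), the augmentation induces a surjection
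\[\HH_{g-1}(\cI_g;N^+\otimes U)\longrightarrow\HH_{g-1}(\cI_g;W\otimes U).\]

The operators $E_c$ make sense as soon as $\omega(x,c)\equiv0\pmod\ell$. Allowing all nonempty nonseparating multicurves that satisfy this congruence, we get a larger complex $N^+_\ell\supset N^+$. The stabilizer $G\subset\Mod_g$ of $x\bmod\ell$ acts on $W$ and on $N^+_\ell$. The composition of the above surjection with \eqref{eq:zero} factors through $\HH_{g-1}(G;N^+_\ell\otimes U)$, so it is enough to prove that this group vanishes.

Let $\sigma$ be one of these multicurves. The surface $P=\Sigma_g\setminus\sigma$ has genus $h=g-|\sigma|$, and $\sigma$ lies in degree $g-1-h$. The group $G\cap K_P$ has finite index in the stabilizer of $\sigma$ in $G$. By the transfer and the equivariant homology spectral sequence, it is enough to prove that
\[\HH_j(G\cap K_P;W_{\Omega_1}(\sigma)\otimes U)=0\quad\text{for $j\leq h$}.\]
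Induce $W_{\Omega_1}(\sigma)$ to $K_P$. Let $V'$ be an irreducible summand on which the twists about $\sigma$ act trivially, so $V'$ is a level representation of $\Mod(P)$. By Shapiro's lemma and Lemma \ref{lem:restrict}, we are reduced to proving that $\ex(V')\geq1$.

We claim that $D_z^{48}\neq1$ on $V'$ for every puncture $z$ of $P$. Say that $z$ is a side of $c\in\sigma$. Modulo $\ell$, the class $x$ is orthogonal to $\sigma$ and so comes from $\HH_1(P)$. Pushing $z$ around a loop in this class and correcting by a power of the twist about $c$, we get an element of $G\cap K_P$ that acts modulo $\ell$ as $e_{x,c}^{\pm1}$. Its $48$th power fixes no nonzero vector of $W_{\Omega_1}(\sigma)$. By Frobenius reciprocity, $V'$ and $W_{\Omega_1}(\sigma)$ share a constituent as representations of $G\cap K_P$. The claim follows.

If $h\geq3$, Proposition \ref{prop:one} now finishes the proof. For $h\leq2$, Corollary \ref{cor:sep}(a) lets us assume that all $\pair{i,j}=1$. Then $h\neq0$, since in genus $0$ this would force $D_z=1$. If $h=1$, then $P$ has at least six punctures, and we let $J$ consist of all but one of them. If $h=2$, then $P$ has at least four punctures, and we let $J$ consist of all of them. In both cases Lemma \ref{lem:conf} gives $\HH_j(B_J;V')=0$ for $j\leq2$, so $\ex(V')\geq1$.
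\end{proof}

\subsection{General surfaces}
We now add punctures and boundary components.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We can use complex coefficients. Let $V$ be an irreducible representation of $\Mod_{g,p}^b/\Mod_{g,p}^b(\ell)$ on which $\Mod_{g,p}^b(\ell_0)$ acts nontrivially. By Shapiro's lemma, it is enough to prove that
\[\HH_k\bigl(\Mod_{g,p}^b;V\otimes\HH_1(\Sigma_{g,p}^b;\C)^{\otimes r}\bigr)=0\quad\text{for $k\leq g-1$}.\]
Set $n=p+b$ and $S=\Sigma_{g,n}$. The group $\Mod_{g,p}^b$ is a central extension of $\Mod(S)$ by the boundary twists, which act trivially on the coefficients. The tensor power has a filtration whose quotients are algebraic representations of $\Sp_{2g}$. Embed $\widehat S$ in a closed surface so that the induced map on $\HH_1(-;\Z/\ell)$ is injective. Then $V$ is a level representation of $\Mod(S)$, and it is enough to prove that $\ex(V)\geq0$.

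If some $D_z\neq1$, this is Proposition \ref{prop:zero}. Otherwise $V$ factors through $\Mod_g$, because the point-pushing subgroups generate the kernel of $\Mod(S)\to\Mod_g$. The map $\Mod_{g,n}(\ell)\to\Mod_g(\ell)$ is onto \cite[\S2]{PutmanStable}, so $V$ satisfies the hypothesis of Theorem \ref{thm:closed}. The spectral sequence of \cite{Totaro} gives each $\HH_j(\Conf_n(\Sigma_g);\C)$ a filtration with algebraic quotients. Theorem \ref{thm:closed} therefore shows that
\[\HH_i\bigl(\Mod_g;V\otimes U\otimes\HH_j(\Conf_n(\Sigma_g);\C)\bigr)=0\quad\text{for $i\leq g-1$ and all $j$}.\]
The Hochschild--Serre spectral sequence now gives $\ex(V)\geq0$.
\end{proof}

\section{An unstable class in degree $g$}\label{sec:theta}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $L$ be the ring of integers of $\Q(\sqrt{-s})$. With the form $\operatorname{tr}(v\overline w)$, it is an even lattice of rank $2$ and level $s$, and $a=1/\sqrt{-s}$ lies in its dual. On the Siegel upper half space, define
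\[\vartheta=\sum_{v\in(a+L)^g}\exp(2\pi i\,\overline v^{\,t}\tau v)\;(d\tau\,v)_1\wedge\cdots\wedge(d\tau\,v)_g.\]
Each term is closed, since $\overline v^{\,t}d\tau\,v$ is a linear combination of the $(d\tau\,v)_j$. The polynomial $v\mapsto v^{\otimes g}$ is pluriharmonic. By the transformation law for theta series with harmonic coefficients \cite[Chapter II]{Freitag}, its theta series has weight $\operatorname{Sym}^g\otimes\det$ for the principal congruence subgroup $\Sp_{2g}(\Z,s)$. Since $d\tau$ transforms to $(C\tau+D)^{-t}\,d\tau\,(C\tau+D)^{-1}$, the form $\vartheta$ is invariant under that subgroup. Its cohomology class pulls back to a class $\theta\in\HH^g(\Mod_{g,p}^b(\ell);\C)$.

On diagonal matrices, $\vartheta$ restricts to $f(\tau_{11})d\tau_{11}\wedge\cdots\wedge f(\tau_{gg})d\tau_{gg}$, where
\[f(\tau)=\sum_{v\in a+L}v\exp(2\pi i|v|^2\tau)\]
is a cusp form of weight $2$. The only units of $L$ are $\pm1$ and $-a\notin a+L$, so the coefficient of $\exp(2\pi i\tau/s)$ in $f$ is $a\neq0$. Hence the class of $\vartheta$ is nonzero on $\SL_2(\Z,\ell)^g$. The group $\SL_2(\Z,\ell)$ is free, so $g$ disjoint one-holed tori give a lift of $\SL_2(\Z,\ell)^g$ to $\Mod_{g,p}^b(\ell)$. Thus $\theta\neq0$.

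Finally, $|v_1|^2\in1/s+\Z$, so $\tau_{11}\mapsto\tau_{11}+1$ multiplies $\vartheta$ by $\exp(2\pi i/s)$. The class $\theta$ is therefore not invariant under $\Mod_{g,p}^b$, and so does not come from $\HH^g(\Mod_{g,p}^b;\C)$. Dualizing gives the proposition.
\end{proof}

\end{document}
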